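\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec,hyperref}
\titleformat{\subsection}{\it}{\thesubsection.\enspace}{1pt}{}
\newtheorem{theo}{Theorem}[section]
\newtheorem{rema}[theo]{Remark}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lr}[1]{\langle #1\rangle}

\begin{document}

\title{Non-uniqueness of entropy solutions for the Landau equation with moderately soft potentials and arbitrarily small hydrodynamic quantities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We study the spatially inhomogeneous Landau equation on $\R^3\times\R^3$ with exponent $\gamma\in(-2,0)$. We construct a nonnegative $C^\infty$ initial datum that gives rise to two different weak solutions. Both are locally bounded, conserve mass, momentum and energy locally, and obey the entropy inequality. Their mass, energy and entropy densities are uniformly bounded and can be made arbitrarily small, as can any fixed number of their moments. Thus these physical requirements do not determine the solution. The datum is a sequence of cold, finely striped clouds whose encounters accumulate at the initial time. In one solution, each cloud passes through the gaps of the next. In the other, each cloud blurs the stripes of the next. The Coulomb case $\gamma=-3$ is not covered.
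\end{abstract}

\noindent {\sl Keywords:} Non-uniqueness, Landau equation, soft potentials, vacuum

\vskip 0.2cm
\noindent {\sl AMS Subject Classification:} 35Q20, 35A02, 82C40

\vspace*{10pt}
\tableofcontents

\section{Introduction}
The subject of this paper is the Landau equation
\begin{equation}\label{e:L}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big(f_*\nabla_vf-f\nabla_{v_*}f_*\big)\,dv_*,
\qquad a(z)=|z|^{\gamma}\big(|z|^2\mathrm{Id}-z\otimes z\big).
\end{equation}
The unknown $f(t,x,v)\geq0$ is a particle density on $\R^3\times\R^3$, and $f_*=f(t,x,v_*)$. We take $\gamma\in(-2,0)$, the range of moderately soft potentials. With convolutions in $v$, put
\[
\rho[f]=\int f\,dv,\qquad A[f]=a*f,\qquad b[f]=-2(|z|^\gamma z)*f,\qquad c[f]=2(\gamma+3)|z|^\gamma*f.
\]
The right-hand side of \eqref{e:L} then equals $A[f]:\nabla_v^2f+c[f]f$. For any orthogonal matrix $R$, the map
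\begin{equation}\label{scale}
(Sf)(t,x,v)=2^{\gamma-1}f(t/16,\,Rx/8,\,2Rv)
\end{equation}
sends solutions to solutions. At corresponding points, and up to conjugation by $R$, it multiplies $A$ by $1/64$, $c$ by $1/16$ and $\rho$ by $2^{\gamma-4}$.

For data with finite mass, energy and entropy, the theory starts from the compactness theorem of Lions \cite{Lions}. Villani \cite{Villani} and Alexandre--Villani \cite{AV} obtained global renormalized solutions with a defect measure, which satisfy the entropy inequality. These works leave uniqueness open. For spatially homogeneous solutions with $\gamma\in(-2,0)$, Fournier--Gu\'erin \cite{FG} proved that finite entropy and finitely many moments do guarantee uniqueness.

In the inhomogeneous case, uniqueness is known in classes with more regularity. Guo \cite{Guo} treated perturbations of a Maxwellian, and Luk \cite{Luk} treated small regular data near vacuum. Henderson--Snelson--Tarfulea proved local well-posedness in Sobolev spaces \cite{HST1}. They later proved existence for bounded data with polynomial decay, with uniqueness under H\"older continuity and a lower bound on the data \cite{HST2}. A parallel line of work derives regularity from pointwise bounds on the mass, energy and entropy densities; see \cite{GIMV,CSS,HS}. For $\gamma\in(-2,0)$, upper bounds on the mass and energy densities are enough to continue a classical solution \cite{HST1}.

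Negative results are recent. Gismondi--Golding--Novack \cite{GGN} found a threshold between rigidity and flexibility for the isotropic Landau equation. They conjectured that renormalized solutions of the inhomogeneous Landau and Boltzmann equations are non-unique for a dense class of data. The closest results to ours are the preprints \cite{OAI1,OAI2}. They prove non-uniqueness of renormalized solutions of the periodic hard-sphere Boltzmann equation, in \cite{OAI2} with exact local conservation laws. They concern a collision operator with angular cutoff and do not apply to \eqref{e:L}.

Infinite chains of interactions have been used to break uniqueness in several other models. We mention Norris \cite{Norris} for coagulation, Bressan--Nguyen \cite{BN} for sticky particles, and Coiculescu--Palasek \cite{CP} for the Navier--Stokes equations. In \cite{CP}, each scale decides the fate of the next larger one, and the chain accumulates at $t=0$. We borrow this architecture.

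\subsection{Main result}
Write $\lr{v}=(1+|v|^2)^{1/2}$. For $m\geq6$ and $1<p<3$, set
\[
\|g\|_{m,p}\triangleq\sup_{x\in\R^3}\lr{x}^m\big\|\lr{v}^mg(x,\cdot)\big\|_{L^1\cap L^p(\R^3)}.
\]
This norm controls the mass, energy and entropy densities pointwise, as well as their integrals. The entropy is $H(g)=\iint g\log g$. The entropy dissipation up to time $t$ is
\begin{equation}\label{diss}
\mathcal D_t(f)\triangleq\sup_{\Phi}\Big\{-\int ff_*\Big[(\nabla_v-\nabla_{v_*})\cdot(a\Phi)+\tfrac12a\Phi\cdot\Phi\Big]\,dv\,dv_*\,dx\,ds\Big\}.
\end{equation}
Here $\Phi$ runs over smooth vector fields with compact support in $(0,t)\times\R^3\times\{v\neq v_*\}$. For smooth positive $f$, this is the usual expression $\frac12\int ff_*\,a\Xi\cdot\Xi$ with $\Xi=\nabla\log f-\nabla\log f_*$.

\begin{defi}\label{defsol}
Let $f\geq0$ be locally bounded on $[0,1]\times\R^6$ and weakly continuous in time with values in $L^1(\R^6)$, with $\sup_t\|f(t)\|_{m,p}<\infty$. We call $f$ an entropy solution with datum $f_0=f(0)$ if the following hold.
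\begin{itemize}
\item For all $\psi\in C_c^\infty([0,1)\times\R^6)$,
\begin{equation}\label{weak}
\int f\big(\partial_t\psi+v\cdot\nabla_x\psi+A[f]:\nabla_v^2\psi+2b[f]\cdot\nabla_v\psi\big)+\int f_0\psi(0)=0.
\end{equation}
\item $\partial_t\int f\phi\,dv+\nabla_x\cdot\int vf\phi\,dv=0$ in distributions, for $\phi=1,v_1,v_2,v_3,|v|^2$.
\item $H(f(t))+\mathcal D_t(f)\leq H(f_0)$ for all $t\in[0,1]$.
\end{itemize}
\end{defi}

\begin{theo}[Non-uniqueness]\label{main}
Let $\gamma\in(-2,0)$, $m\geq6$, $1<p<3$ and $\varepsilon>0$. There is a nonnegative $f_0\in C^\infty(\R^6)$, vanishing for $|x|\geq\varepsilon$, for which \eqref{e:L} has two distinct entropy solutions $f^-$ and $f^+$ with
\[
\sup_{t\in[0,1]}\|f^\pm(t)\|_{m,p}\leq\varepsilon.
\]
Their mass densities differ on an open subset of $(0,\varepsilon)\times\R^3$.
\end{theo}

\begin{rema}
No renormalization or defect measure is needed in \eqref{weak}, and no energy is created or lost. We know of no earlier example of non-uniqueness for \eqref{e:L} in a class with the conservation laws and the entropy inequality. By \cite{FG}, spatial dependence is essential. The datum has vacuum regions and is unbounded along a sequence of velocities tending to infinity, so there is no conflict with \cite{Luk,HST1,HST2}.
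\end{rema}

\begin{rema}
The proof uses $\gamma+2>0$ to make the collisions within a cold cloud negligible. It says nothing about $\gamma\leq-2$, and in particular about the Coulomb case. We also do not prove the density assertion in the conjecture of \cite{GGN}.
\end{rema}

Theorem \ref{main} follows by compactness from the next statement about classical solutions.

\begin{prop}\label{mainprop}
Let $\gamma,m,p,\varepsilon$ be as in Theorem \ref{main}. There exist a nonnegative $f_0\in C^\infty(\R^6)$ vanishing for $|x|\geq\varepsilon$, a locally bounded function $G$ with $\sup_{t\in[0,1]}\|G(t)\|_{m,p}\leq\varepsilon$, a nonempty open set $O\subset(0,\varepsilon)\times\R^3$, a number $\beta>0$, and two sequences $f^{n,\pm}$ of classical solutions on $[0,1]$, such that
\[
0\leq f^{n,\pm}\leq G,\qquad f^{n,\pm}(0)\to f_0\ \text{pointwise},\qquad \rho[f^{n,-}]\leq\beta\ \text{ and }\ \rho[f^{n,+}]\geq2\beta\ \text{ on }O.
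\]
\end{prop}

\subsection{Main idea of the construction}
The datum is a sum of clouds. Cloud $k$ has speed of order $2^k$ and starts at distance of order $8^{-k}$ from the origin. At time $16^{-k}$, cloud $k+1$ passes through it. No other pairs meet. Each cloud is locally almost monokinetic, so it hardly collides with itself. It carries two systems of stripes in phase space.

\noindent
$\bullet$ The \emph{receiving stripes} become visible in physical space when cloud $k+1$ arrives. At that moment cloud $k$ occupies a periodic family of thin slabs.

\noindent
$\bullet$ The \emph{emitting stripes} become visible when cloud $k$ reaches cloud $k-1$. At that moment cloud $k$ has thin periodic gaps, placed exactly over the slabs of cloud $k-1$.

If the gaps of cloud $k+1$ are empty, the two clouds interleave without touching, and the gaps of cloud $k$ stay empty. If they are filled, cloud $k$ receives a small diffusive kick in velocity. Free transport turns this kick into a displacement comparable to the period of its emitting stripes, so its gaps are filled too. Both states reproduce themselves. A change in cloud $n$, which disappears as $n\to\infty$, therefore decides the state of the whole chain. The sensitivity of such stripes to weak velocity diffusion is the effect familiar from plasma echoes \cite{SO}.

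Three features make this picture provable.

\textbf{(i)} Every collision is weak compared with the local velocity spread of the cloud, although not compared with its stripes. Hence both solutions lie below one barrier, and no derivative estimates are needed.

\textbf{(ii)} The faster cloud is also scattered during an encounter, and we must still know its density. The matrix $a(z)$ vanishes in the direction of $z$. We rotate the geometry at each step so that this is the direction normal to the receiving stripes of the faster cloud. Those stripes then survive.

\textbf{(iii)} We only know the diffusion coefficient up to a factor $2$. Thin gaps are filled nevertheless, by a barrier for the corresponding extremal operator.

\section{Preliminaries}
\subsection{The backward diffusion}
Let $f$ be a classical solution given by Lemma \ref{HST}, and write $A=A[f]$, $c=c[f]$. On compact time intervals, $c$ is bounded and $|A|\leq C\lr v^2$. Since $A\geq0$ is $C^2$ in $(x,v)$, its square root is locally Lipschitz \cite{SV}. So from each point $(t,x,v)$ there is a unique non-exploding diffusion $Z_s=(x_s,v_s)$, with $s$ \emph{decreasing} from $t$ to $0$, such that
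\[
x_s=x-\int_s^tv_r\,dr,\qquad v_s\text{ is a martingale with covariation }2\int_s^tA(r,Z_r)\,dr.
\]
Martingales and stopping times always refer to this reversed time. It\^o's formula gives the following standard facts; the first was applied to \eqref{e:L} in \cite{HST1}.

\begin{lemm}\label{ito}
\begin{enumerate}
\item[(a)] $f(t,x,v)=\E\big[f(0,Z_0)\exp\int_0^tc(s,Z_s)\,ds\big]$.
\item[(b)] Let $\Psi>0$ be bounded and $C^2$. Suppose that $(\partial_t+v\cdot\nabla_x)\Psi\geq0$ and $A:\nabla_v^2\Psi\leq r(s)\Psi$ along the path up to a stopping time. Then $e^{-\int_s^tr}\Psi(s,Z_s)$ is a supermartingale up to that time.
\item[(c)] For a constant $\theta$, the process $(x_s)_i-(s+\theta)(v_s)_i$ is a martingale. Its quadratic variation has rate $2(s+\theta)^2A_{ii}$.
\end{enumerate}
\end{lemm}

\subsection{Notation and parameters}
In \eqref{scale} we fix $Rx=(x_2,x_3,x_1)$. Working \emph{in frame $k$} means replacing $f$ by $S^kf$ and using the corresponding variables. The original time interval $[0,1]$ becomes $[0,16^k]$ in frame $k$. Put
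\[
U=(1,4,2),\qquad X^0=\tfrac1{73}(512,8,64),\qquad(\theta_1,\theta_2,\theta_3)=(256,1,16).
\]
These vectors satisfy
\begin{equation}\label{UX}
2RU-U=X^0-\tfrac18RX^0=7e_1.
\end{equation}
In any frame we use the functions
\begin{gather*}
y=x-X^0-tU,\qquad u=v-U,\qquad \xi_i=y_i-(t+\theta_i)u_i,\\
z_P=y_2+(1-t)u_2=\xi_2+2u_2,\qquad z_K=y_3+(16-t)u_3=\xi_3+32u_3.
\end{gather*}
The functions $u,\xi,z_P,z_K$ are constant under free transport, so they are martingales along $Z$. Eliminating $u$ gives
\begin{equation}\label{zz}
z_P=\frac{2y_2}{t+1}+\frac{t-1}{t+1}\,\xi_2,\qquad z_K=\frac{32y_3}{t+16}+\frac{t-16}{t+16}\,\xi_3.
\end{equation}

Fix $0\leq\varphi\in C_c^\infty(B_1)$ with integral $1$. Fix $\chi_0\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac34,\frac34]$, and let $\chi(u)=\prod_i\chi_0(u_i)$. We then choose parameters in the following order.

\begin{enumerate}
\item Take $\Lambda$ with $\Lambda^{\min\{1,\,2+\gamma,\,3/p-1\}}\geq2^{5m+7}$, and then $q\geq m+10$ with $2^{q-2}\geq\Lambda^3$. Set $w_k=\Lambda^{-k}$.
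\item Set $b_0=\frac{225}{32}\,7^{\gamma+2}2^{4-\gamma}$ and $\mu_*=\frac{17}{56}b_0\int\chi_0$. Let $\eta$ and $W$ be given by Lemma \ref{Wlemma}. Fix smooth $1$-periodic functions $P\geq0$ and $0\leq K\leq1$ with
\[
\int_0^1P=1,\qquad P(z)=0\ \text{ if }\dist(z,\Z)\geq\eta,\qquad
K(z)=\begin{cases}0,&\dist(z,\Z)\leq3\eta,\\1,&\dist(z,\Z)\geq4\eta.\end{cases}
\]
\item Take $\vartheta\in(0,\frac1{10})$ so small that
\begin{equation}\label{vartheta}
2\exp\Big(-\frac{\eta^2}{1200\,b_0\vartheta}\Big)\leq\frac\vartheta2,\qquad100\,b_0\vartheta\,\|\partial_z^2W\|_{L^\infty}\leq\frac18.
\end{equation}
\item Take $h>0$ small and set $\tau=h^2$. The two \emph{encounter windows} are $I=[1-50\tau,1+50\tau]$ and $I'=16I$.
\item Take the integer $k_0$ large, depending on everything above and on $\varepsilon$.
\end{enumerate}

Constants in $\lesssim$ and $O(\cdot)$ may depend on the choices in steps 1--3, but not on $h,k_0,k,n$. We write $o(1)$ for a quantity that becomes arbitrarily small when first $h$ is taken small and then $k_0$ large, uniformly in $n\geq k\geq k_0$ and in the point considered. In frame $k$ we abbreviate $w=w_k$. Note that $w_{k\pm1}$ and $w_{k-2}$ are fixed multiples of $w$.

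\subsection{Organization of the paper}
Section \ref{sec3} defines the clouds and describes their geometry. Section \ref{sec4} bounds the solutions with finitely many clouds. Section \ref{sec5} shows that each cloud passes its state to the next. Section \ref{sec6} proves Proposition \ref{mainprop} and Theorem \ref{main}. The appendices contain two quoted results and the barrier $W$.

\section{Construction of the initial data}\label{sec3}

\begin{defi}\label{data}
For $k\geq k_0$, the cloud $F_k$ is the function given at time $0$ in frame $k$ by
\[
\alpha_k\,\varphi\Big(\frac{\xi}{w_k}\Big)\chi\Big(\frac u\tau\Big)P\Big(\frac{z_P}{hw_k}\Big)K\Big(\frac{z_K}{8hw_{k-1}}\Big),\qquad
\alpha_k\triangleq\frac{w_{k-2}^2}{w_k^3}\prod_{i=1}^3(16+\theta_i).
\]
Let $\widetilde F_k$ be the same function with the factor $K$ replaced by $1$. In the original variables, define
\[
f_0\triangleq\sum_{k\geq k_0}F_k,\qquad f_0^{n,-}\triangleq\sum_{k=k_0}^nF_k,\qquad f_0^{n,+}\triangleq\sum_{k=k_0}^{n-1}F_k+\widetilde F_n.
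\]
\end{defi}

In the original variables, $F_k$ and $\widetilde F_k$ are supported where $|x|\lesssim8^{-k}$ and $|v|\approx2^k$. So the sum is locally finite, $f_0$ is smooth and vanishes for $|x|\geq\varepsilon$, and $f_0^{n,\pm}\to f_0$ pointwise.

Under free transport, cloud $k$ stays in the cube $\{|y|_\infty\leq(257+t)\tau\}$ of frame $k$. We measure the distance to this cube by
\[
d_k(t,x)\triangleq t^{-1}\big(|y|_\infty-(257+t)\tau\big)_+,
\]
computed in frame $k$ and then regarded as a function on space-time. We say that two clouds \emph{meet} at a given time if they are clouds $k$ and $k+1$, and the time lies in $I$ in frame $k$. Equivalently, it lies in $I'$ in frame $k+1$.

\begin{lemm}\label{sep}
Let $j\neq k$. At any time at which clouds $j$ and $k$ do not meet, and for every $x$,
\[
d_k\geq\frac\tau2\qquad\text{or}\qquad d_j\geq\frac\tau2\,2^{(k-j)_+}.
\]
\end{lemm}

\begin{proof}
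Consider clouds $k$ and $k+\ell$, with $\ell\geq1$, in frame $k$. The second cube has centre $8^{-\ell}R^\ell X^0+2^\ell tR^\ell U$ and half-side $(257\cdot8^{-\ell}+2^\ell t)\tau$. By \eqref{UX}, the difference of the centres is $-Y_\ell+tV_\ell$, where
\[
Y_\ell=7\sum_{i<\ell}8^{-i}R^ie_1,\qquad V_\ell=7\sum_{i<\ell}2^iR^ie_1,
\]
and $R^ie_1$ runs cyclically through $e_1,e_3,e_2$.

For $\ell=1$ the difference is $7(t-1)e_1$. For $t\notin I$ we have $7|t-1|\geq(290+5t)\tau$, so the cubes are at $|\cdot|_\infty$-distance at least $2\tau t$.

For $\ell\geq2$ we have $(Y_\ell)_3\leq\frac18(Y_\ell)_1$ and $(V_\ell)_3\geq\frac29(V_\ell)_1$, with $(Y_\ell)_1\geq7$ and $(V_\ell)_1\geq2^{\ell-1}$. Hence the linear form $x_3-x_1/6$ is $\gtrsim1+2^\ell t$ on $-Y_\ell+tV_\ell$. Both half-sides are $O(\tau(1+2^\ell t))$, so the cubes are at distance at least $2^\ell\tau t$.

In frame $k$, the distances from $x$ to the two cubes are $td_k$ and $2^\ell td_{k+\ell}$. In both cases we conclude that $d_k\geq2^\ell\tau/2$ or $d_{k+\ell}\geq\tau/2$. This gives the claim for either ordering of the indices.
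\end{proof}

\section{Estimates on the truncated solutions}\label{sec4}
Let $f$ be the classical solution with datum $f_0^{n,-}$ or $f_0^{n,+}$. Following Lemma \ref{ito}(a), we split it as $f=\sum_{k=k_0}^nf_k$, where
\begin{equation}\label{fk}
f_k(t,x,v)\triangleq\E\Big[F_k(Z_0)\exp\int_0^tc(s,Z_s)\,ds\Big].
\end{equation}
For the datum $f_0^{n,+}$, we use $\widetilde F_n$ in place of $F_n$. The diffusion $Z$ is always that of the full solution $f$.

In frame $k$, define $D\geq0$ and three weights by
\begin{gather*}
D^4\triangleq\sum_i(|u_i|-\tau)_+^4+t^{-4}\sum_i(|y_i-tu_i|-257\tau)_+^4,\\
\Psi_1\triangleq\Big(1+\frac{D^4}{w^2}\Big)^{-q},\qquad\Psi_2\triangleq\Big(1+\frac{|\xi|^2}{w^2}\Big)^{-q},\qquad\Gamma_k\triangleq\min\{\Psi_1,\Psi_2+w^q\}.
\end{gather*}
Then $d_k\leq2D$ and $\lr v\lesssim1+D$. The \emph{core} of cloud $k$ is the set $\mathcal N_k=\{D\leq w^{1/4}\}$. Put $M=\|\varphi\|_{L^\infty}\|P\|_{L^\infty}$.

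\begin{prop}\label{barrier}
The solution $f$ exists on $[0,1]$. For $k_0\leq k\leq n$, in frame $k$,
\begin{equation}\label{bar}
f_k\leq2^{q+2}M\alpha_k\Gamma_k.
\end{equation}
\end{prop}

We first record what \eqref{bar} implies for the coefficients. Since $\alpha_k\lesssim w^{-1}$ and a minimum is at most the geometric mean, \eqref{bar} gives
\begin{equation}\label{bar2}
f_k\lesssim\alpha_k\Gamma_k\lesssim w^{-1}\Big(1+\frac{d_k}{\sqrt w}\Big)^{-q}\lr v^{-q}\Big[\Big(1+\frac{|\xi|}{w}\Big)^{-q}+w^{q/2}\Big].
\end{equation}

\begin{lemm}\label{coef}
Suppose that \eqref{bar} holds for all clouds up to some original time $T\leq1$. Then, up to that time, the following hold in frame $k$.
\begin{enumerate}
\item[(a)] $\int\|c[f]\|_{L^\infty}dt=o(1)$.
\item[(b)] $\int\big\|\,|A[f]|/(D^2+w)\big\|_{L^\infty}dt=o(1)$.
\item[(c)] In $\mathcal N_k$ we have $|A[f_k]|\lesssim w^{2+\gamma}(|\xi|^2+w^2)$ and $|A[f_{k\pm1}]|\lesssim w^2$.
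\item[(d)] In $\mathcal N_k$, if $j\neq k$ and cloud $j$ does not meet cloud $k$ at the time considered, then $|A[f_j]|+\rho[f_j]\lesssim2^{-|j-k|}w^3$.
\end{enumerate}
\end{lemm}

\begin{proof}
In frame $k$, let $\bar v(t,x)$ be the velocity at which $\xi=0$. Then $|v-\bar v|\leq|\xi|$ and $|\bar v|\lesssim1+d_k$. We integrate \eqref{bar2} against $1$, $|v-v_*|^{\gamma+2}$ and $|v-v_*|^\gamma$. This gives $c[f_k]\lesssim w^{2+\gamma}$ and
\begin{gather}
|A[f_k]|\lesssim w^2(|\xi|+w)^{2+\gamma}+w^{q/2-1}\lr v^2,\label{self}\\
\rho[f_k]+\lr v^{-2}|A[f_k]|\lesssim w^2\Theta_k,\qquad\Theta_k\triangleq\big(1+d_k/\sqrt{w_k}\big)^{2-q}.\nonumber
\end{gather}
The integral in (a) is the same in all frames and is $\lesssim\sum_{j\geq k_0}16^jw_j^{2+\gamma}=o(1)$. The first bound in (c) follows from \eqref{self}, because $\gamma<0$ and $|v|\lesssim1$ in $\mathcal N_k$.

Let $\ell=j-k$. Passing from frame $j$ to frame $k$, we get
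\begin{equation}\label{cross}
|A[f_j]|\lesssim16^\ell w_j^2\,(2^\ell+|v|)^2\,\Theta_j,\qquad\rho[f_j]\lesssim2^{(4-\gamma)\ell}w_j^2\,\Theta_j.
\end{equation}
This gives the second bound in (c). It also gives $\sum_{j\geq k-1}|A[f_j]|\lesssim w^2\lr v^2$.

Suppose that the second alternative of Lemma \ref{sep} holds. By the choice of $q$ and $k_0$, we have $\Theta_j\lesssim w_j\Lambda^{-3(k-j)_+}$. Then \eqref{cross} yields
\begin{equation}\label{far}
\rho[f_j]+\lr v^{-2}|A[f_j]|\lesssim2^{-|\ell|}w^3.
\end{equation}
In $\mathcal N_k$ the first alternative is impossible, so (d) follows.

Finally, let $j\leq k-2$. Either \eqref{far} holds, or $D\geq\tau/4$. In the latter case \eqref{cross} gives $|A[f_j]|\lesssim16^\ell w_j^2\tau^{-2}D^2$. Summing over all $j$,
\[
\frac{|A[f]|}{D^2+w}\lesssim w+\tau^{-2}\sum_{j\geq k_0}16^{j-k}w_j^2.
\]
Integration over a time interval of length at most $16^k$ proves (b).
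\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
Both $\Psi_1$ and $\Psi_2$ are $C^2$ for $t>0$ and nondecreasing under free transport. Direct differentiation gives
\[
|\nabla_v^2\Psi_1|\lesssim\frac{\Psi_1}{D^2+w},\qquad|\nabla_v^2\Psi_2|\lesssim\frac{(1+t)^2}{|\xi|^2+w^2}\,\Psi_2.
\]
Define, in frame $k$,
\[
r_0(t)=\|c[f]\|_{L^\infty},\qquad r_1(t)=\sup\frac{|A[f]:\nabla_v^2\Psi_1|}{\Psi_1},\qquad r_2(t)=\sup_{\mathcal N_k}\frac{|A[f]:\nabla_v^2\Psi_2|}{\Psi_2},
\]
and $L_k(t)=\int_0^t(r_0+r_1+r_2)$.

\textbf{Step 1. A bound in terms of $L_k$.} Let $\mathcal H$ be the event that the initial value of cloud $k$ is positive at $Z_0$. On $\mathcal H$ we have $\Psi_1(s,Z_s)=1$ for small $s$, and $\Psi_2(0,Z_0)\geq2^{-q}$. Lemma \ref{ito}(b) and Fatou's lemma give
\[
\PP(\mathcal H)\leq e^{\int r_1}\Psi_1(t,x,v).
\]
Outside $\mathcal N_k$ we have $\Psi_1\leq w^q$. So, by optional stopping, the probability that $\mathcal H$ occurs and the path leaves $\mathcal N_k$ is at most $e^{\int r_1}w^q$. By Lemma \ref{ito}(b) applied to $\Psi_2$, the probability that $\mathcal H$ occurs and the path stays in $\mathcal N_k$ is at most $2^qe^{\int r_2}\Psi_2(t,x,v)$. In view of \eqref{fk},
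\begin{equation}\label{step1}
f_k(t)\leq2^qe^{L_k(t)}M\alpha_k\Gamma_k(t).
\end{equation}

\textbf{Step 2. Continuity argument.} The functions $L_k$ are continuous and vanish at $0$. Indeed, $c[f]$ and $\lr v^{-2}A[f]$ are bounded on compact subintervals of the lifespan. As long as $L_k\leq1$ for all $k$, \eqref{step1} implies \eqref{bar}, so Lemma \ref{coef} applies. Parts (a) and (b) give $\int(r_0+r_1)=o(1)$. Parts (c) and (d) give
\[
r_2(t)\lesssim(1+t)^2\big(w^{2+\gamma}+w+\mathbf 1_{I\cup I'}(t)\big),\qquad\text{so}\qquad\int r_2\lesssim16^{3k}(w^{2+\gamma}+w)+\tau=o(1).
\]
Thus $L_k\leq\frac12$ for all $k$. It follows that \eqref{bar} holds on the part of $[0,1]$ where $f$ exists. By \eqref{bar2}, the mass and energy densities are bounded there. Lemma \ref{HST} shows that $f$ exists on all of $[0,1]$.
\end{proof}

\section{Propagation of the two states}\label{sec5}
We now describe cloud $k$ during the window $I'$ of frame $k$, in which it reaches cloud $k-1$. For $t\in I'$, set
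\[
\varrho_k(t,x)\triangleq\frac{\rho[f_k]}{w_{k-2}^2},\qquad\chi_*(y)\triangleq\prod_{i=1}^3\chi_0\Big(\frac{y_i}{(16+\theta_i)\tau}\Big),\qquad
\mathcal G_k\triangleq\Big\{\dist\Big(\frac{4y_3}{(t+16)hw_{k-1}},\Z\Big)<2\eta\Big\}.
\]
The set $\mathcal G_k$ is the union of the gaps of cloud $k$.

\begin{defi}
Cloud $k$ is \emph{open} if $\varrho_k\leq\vartheta$ on $\mathcal G_k$ for all $t\in I'$. It is \emph{filled} if $\varrho_k\geq\frac12\chi_*-\vartheta$ for all $t\in I'$ and all $x$.
\end{defi}

\subsection{The density of a cloud}
Fix $t\in I'$ and a starting point $(x,v)$ with $D\leq\frac12w^{1/4}$ and $|\xi|\leq w/h$. Stop the diffusion when one of the increments from the starting point reaches its threshold:
\begin{equation}\label{stop}
|\Delta\xi|=w,\qquad|\Delta u|=w,\qquad|\Delta z_P|=\tfrac12\eta hw.
\end{equation}
Let $\mathcal E$ be the event that this does not happen before time $0$ is reached. Define
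\[
N_s\triangleq\frac{z_K(s,Z_s)}{8hw_{k-1}},\qquad\kappa(t,x,v)\triangleq\E\big[K(N_0)\mathbf 1_{\mathcal E}\big]\in[0,1].
\]
For the cloud $\widetilde F_n$, replace $K$ by $1$. At all other starting points, put $\kappa=0$.

Before stopping, the path lies in $\mathcal N_k$. To see this, note that $y_i-su_i=\xi_i+\theta_iu_i$ has modulus less than $257\tau$, so the second sum in $D^4$ vanishes. By Lemma \ref{coef}(c),(d), along the stopped path
\begin{equation}\label{Apath}
A[f]=A[f_{k+1}]\mathbf 1_I+A[f_{k-1}]\mathbf 1_{I'}+O\big(h^{-2}w^{4+\gamma}+w^3\big),
\end{equation}
where absent clouds count as zero. The last term is $o(1)\tau^2w^2$.

By \eqref{UX}, the central velocities of clouds $k+1$ and $k-1$ in frame $k$ are $U+7e_1$ and $U-\frac72e_2$. Their parts with $|u|_\infty\geq2\tau$, in their own frames, contribute $O(w^3)$ to $A$ and to $\rho$. This follows from the factor $\Psi_1$ in \eqref{bar}. For the remaining parts, the relative velocity is $-7e_1+O(\tau)$ and $\frac72e_2+O(\tau)$ respectively. Since $a_{22}(z)=|z|^\gamma(z_1^2+z_3^2)$, we obtain along the stopped path
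\begin{equation}\label{aniso}
A_{22}[f_{k-1}]\lesssim\tau^2w^2,\qquad A_{33}[f_{k+1}]=7^{\gamma+2}2^{4-\gamma}w_{k-1}^2\big(\varrho_{k+1}+o(1)\big)\quad\text{for }s\in I.
\end{equation}
Here $\varrho_{k+1}$ is evaluated at the corresponding point of frame $k+1$.

\begin{prop}\label{density}
We have $\PP(\mathcal E)=1-o(1)$. Moreover, for $t\in I'$,
\[
\varrho_k(t,x)=\chi_*(y)\,\bar\kappa(t,x)+o(1),
\]
where $\bar\kappa(t,x)\in[0,1]$ is an average of $\kappa(t,x,v)$ over velocities at which
\begin{equation}\label{supp}
\varphi(\xi/w)\,\chi(u/\tau)\,P\big(z_P/(hw)\big)\neq0.
\end{equation}
(If there is no such velocity, then $\chi_*(y)$ and $\varrho_k(t,x)$ are both $o(1)$.) In particular, $\varrho_k\leq\chi_*+\vartheta$.
\end{prop}

\begin{proof}
By \eqref{Apath} and Lemma \ref{coef}(c), the stopped martingales $\xi$ and $u$ have quadratic variation $O(\tau w^2)$. The rate for $z_P$ is $2(1-s)^2A_{22}$. It is $O(\tau^2w^2)$ in $I$, because of the factor $(1-s)^2$. It is also $O(\tau^2w^2)$ in $I'$, by \eqref{aniso}, and at all other times, by \eqref{Apath}. Hence the quadratic variation of $z_P/(hw)$ is $O(\tau)$. Doob's inequality gives $\PP(\mathcal E)=1-o(1)$.

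The same bounds show that the increments of $\xi/w$, $u/\tau$ and $z_P/(hw)$ are $o(1)$ in mean. The functions $\varphi,\chi,P$ are Lipschitz. From \eqref{fk} and Lemma \ref{coef}(a), we get
\begin{equation}\label{pointwise}
\frac{f_k(t,x,v)}{\alpha_k}=\varphi\Big(\frac\xi w\Big)\chi\Big(\frac u\tau\Big)P\Big(\frac{z_P}{hw}\Big)\kappa(t,x,v)+o(1).
\end{equation}
This also holds at the starting points excluded above. There the first term vanishes, and $f_k/\alpha_k\lesssim h^{2q}+w^q$ by \eqref{bar}. By \eqref{bar2}, the error in \eqref{pointwise} is also $\lesssim(1+|\xi|/w)^{-q}+w^{q/2}\lr v^{-q}$. Its integral in $v$ is therefore $o(1)w^3$.

In the main term, change variables from $v$ to $\xi$. The Jacobian is $\prod_i(t+\theta_i)^{-1}=(1+o(1))\prod_i(16+\theta_i)^{-1}$. On the support of $\varphi$ we have $\chi(u/\tau)=\chi_*(y)+o(1)$. Finally, by \eqref{zz}, $z_P/(hw)$ is an affine function of $\xi_2/w$ with slope comparable to $1/h$. Since $P$ has mean $1$,
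\[
\int\varphi(\xi/w)\,P\big(z_P/(hw)\big)\,d\xi=(1+O(h))\,w^3.
\]
The claim follows from the definition of $\alpha_k$.
\end{proof}

\subsection{The transfer of the state}

\begin{prop}\label{transfer}
Let $k_0\leq k\leq n$.
\begin{enumerate}
\item[(a)] Cloud $n$ is open for the datum $f_0^{n,-}$, and filled for the datum $f_0^{n,+}$.
\item[(b)] If $k<n$ and cloud $k+1$ is open, then cloud $k$ is open.
\item[(c)] If $k<n$ and cloud $k+1$ is filled, then cloud $k$ is filled.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{density}, it suffices to estimate $\kappa$ at starting points satisfying \eqref{supp}. At such a point $|\xi|\leq w$, $|u|_\infty\leq\tau$ and $\dist(z_P/(hw),\Z)\leq\eta$. All processes below are stopped according to \eqref{stop}.

\textbf{The quadratic variation of $N$.} Its rate is
\[
\sigma_s^2=\frac{2(16-s)^2A_{33}}{64\,\tau w_{k-1}^2}.
\]
By \eqref{Apath}, the integral of $\sigma_s^2$ over $s\notin I$ is $o(1)$; in $I'$ we use $(16-s)^2\lesssim\tau^2$. By \eqref{aniso} and the definition of $b_0$,
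\begin{equation}\label{sigma}
\sigma_s^2=\frac{b_0}\tau\big(\varrho_{k+1}+o(1)\big),\qquad s\in I.
\end{equation}
The point $(s,y)$ of frame $k$ has coordinates $(s',y')$ in frame $k+1$, where
\begin{equation}\label{yprime}
s'=16s,\qquad y'=8\big(y_3,\ y_1-7(s-1),\ y_2\big).
\end{equation}

\textbf{Proof of (b).} For $s\in I$, formulas \eqref{yprime} and \eqref{zz} give
\[
\frac{4y_3'}{(s'+16)hw_k}=\frac{2y_2}{(s+1)hw}=\frac{z_P}{hw}+O(\tau/h).
\]
Along the stopped path, $z_P/(hw)$ is within $\frac32\eta$ of $\Z$, and $\tau/h=h$ is small. So the path lies in $\mathcal G_{k+1}$ for $s\in I$, where $\varrho_{k+1}\leq\vartheta$. By \eqref{sigma}, the total quadratic variation of $N$ is at most $100b_0\vartheta+o(1)\leq150b_0\vartheta$.

Now let $(t,x)\in\mathcal G_k$. By \eqref{zz}, the starting value $N_t$ is within $2\eta+O(h)$ of $\Z$. Hence $K(N_0)\neq0$ requires $|N_0-N_t|\geq\eta/2$. The exponential martingale inequality and \eqref{vartheta} give
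\[
\kappa\leq2\exp\Big(-\frac{(\eta/2)^2}{300\,b_0\vartheta}\Big)\leq\frac\vartheta2.
\]
Therefore $\varrho_k\leq\vartheta/2+o(1)\leq\vartheta$ on $\mathcal G_k$.

\textbf{Proof of (a).} For the datum $f_0^{n,-}$ the same argument applies, with $\varrho_{n+1}=0$. For the datum $f_0^{n,+}$ we have $\kappa=\PP(\mathcal E)=1-o(1)$, so $\varrho_n=\chi_*+o(1)$.

\textbf{Proof of (c).} Let $u^0$ be the starting value of $u$. For $s\in I$, along the stopped path, $y_i=(1+\theta_i)u_i^0+o(1)\tau$. By \eqref{yprime},
\[
\frac{|y_1'|}{272\,\tau}=\frac{|y_3|}{34\,\tau}\leq\frac12+o(1),\qquad\frac{|y_3'|}{32\,\tau}=\frac{|y_2|}{4\tau}\leq\frac12+o(1).
\]
So two of the three factors of $\chi_*(y')$ equal $1$, and
\[
\chi_*(y')=\omega(s)+o(1),\qquad\omega(s)\triangleq\chi_0\Big(\frac{8\,(257u_1^0-7(s-1))}{17\,\tau}\Big).
\]
The function $\omega$ is deterministic and supported in $I$. Put $\mu(s)=\frac{b_0}\tau\int_0^s\omega$. Then $\mu(0)=0$ and $\mu(t)=\mu_*$.

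Since cloud $k+1$ is filled, Proposition \ref{density} gives $\frac12\chi_*-\vartheta\leq\varrho_{k+1}\leq\chi_*+\vartheta$. By \eqref{sigma}, we can write along the stopped path
\[
\sigma_s^2=\lambda_s\,\mu'(s)+e_s,\qquad\tfrac12\leq\lambda_s\leq1,\qquad\int|e_s|\,ds\leq200\,b_0\vartheta+o(1).
\]
Apply It\^o's formula to $W(\mu(s),N_s)$ as $s$ decreases. By Lemma \ref{Wlemma}, the drift satisfies
\[
-\mu'(s)\,\partial_\mu W+\tfrac12\sigma_s^2\,\partial_z^2W\leq\tfrac12|e_s|\,\|\partial_z^2W\|_{L^\infty}.
\]
Moreover $W\geq0$ and $W(0,\cdot)\geq1-K$. Using \eqref{vartheta}, we obtain
\[
\E\big[(1-K(N_0))\mathbf 1_{\mathcal E}\big]\leq W(\mu_*,N_t)+\tfrac18+o(1)\leq\tfrac38+o(1).
\]
Hence $\kappa\geq\PP(\mathcal E)-\frac38-o(1)\geq\frac12$, and Proposition \ref{density} shows that cloud $k$ is filled.
\end{proof}

\section{Proof of the main results}\label{sec6}

\begin{proof}[\textbf{Proof of Proposition \ref{mainprop}}]
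Let $f^{n,\pm}$ be the solutions with the data $f_0^{n,\pm}$ of Definition \ref{data}. By Proposition \ref{barrier}, they exist on $[0,1]$ and are bounded by
\[
G\triangleq\sum_{k\geq k_0}G_k,\qquad G_k\triangleq S^{-k}\big(2^{q+2}M\alpha_k\Gamma_k\big).
\]
In frame $k$ we have $\lr x\lesssim16^k(1+d_k)$. So \eqref{bar2} and the choice of $\Lambda$ give
\begin{equation}\label{Gk}
\sup_{t\in[0,1]}\|G_k(t)\|_{m,p}\lesssim2^{(5m+6)k}w_k^{3/p-1}\leq2^{-k}.
\end{equation}
Thus $\sup_t\|G(t)\|_{m,p}\leq\varepsilon$ for $k_0$ large. On a bounded set of original velocities, $D\geq1$ in frame $k$ for all large $k$, and then $G_k\lesssim8^kw_k^{2q-1}$. Hence $G$ is locally bounded.

By Proposition \ref{transfer} and downward induction on $k$, cloud $k_0$ is open for $f^{n,-}$ and filled for $f^{n,+}$, for every $n\geq k_0$. In frame $k_0$, let
\[
O\triangleq\{|t-16|<\tau,\ |y|_\infty<\tau\}\cap\mathcal G_{k_0}.
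\]
This set is open and nonempty, and its original times are less than $\varepsilon$. On $O$ we have $\chi_*=1$ and $d_{k_0}=0$, and no other cloud meets cloud $k_0$. By Lemma \ref{sep} and \eqref{far}, the other clouds contribute $O(w^3)$ to the density. Since $\vartheta<\frac1{10}$, in frame $k_0$,
\[
\rho[f^{n,-}]\leq\tfrac15w_{k_0-2}^2,\qquad\rho[f^{n,+}]\geq\tfrac25w_{k_0-2}^2\qquad\text{on }O.
\]
Returning to the original variables completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $f^n$ be either of the two sequences just constructed. The $f^n$ are classical solutions dominated by $G$. So they satisfy \eqref{weak}, the local conservation laws and the entropy inequality. For the last of these, multiply \eqref{e:L} by $\log(f^n+\delta)$ and a cutoff, and remove the cutoff and $\delta$ using the decay of $G$.

The coefficients $A[f^n]$ and $b[f^n]$ are locally bounded, uniformly in $n$, because $G$ is locally bounded and $\sup_t\|G(t)\|_{m,p}<\infty$. By \eqref{weak}, the integrals of $f^n(t)$ against test functions are equicontinuous in $t$. Passing to a subsequence, we find $0\leq f\leq G$ such that $f^n(t)\rightharpoonup f(t)$ in $L^1\cap L^p$ for every $t$. The limit is weakly continuous in time, and $f(0)=f_0$.

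Next, we have
\[
(\partial_t+v\cdot\nabla_x)f^n=\nabla_v^2:\big(A[f^n]f^n\big)-2\nabla_v\cdot\big(b[f^n]f^n\big).
\]
By Lemma \ref{average}, the velocity averages of $f^n$ converge strongly in $L^2_{\rm loc}$. Products of functions of $(t,x)$, of $v$ and of $v_*$ span a dense set of test functions. It follows that $f^nf^n_*\rightharpoonup ff_*$ weakly-$*$ in $L^\infty_{\rm loc}$. The kernels of $A$ and $b$ are locally integrable, and large $v_*$ are controlled uniformly by $G$. We may therefore pass to the limit in \eqref{weak}. The local conservation laws are linear in $f$ and involve moments of order at most $3$, so they pass to the limit as well.

For each $\Phi$, the expression in \eqref{diss} converges. Hence $\mathcal D_t(f)\leq\liminf\mathcal D_t(f^n)$. By convexity and the uniform moment bounds, $H(f(t))\leq\liminf H(f^n(t))$. By dominated convergence, $H(f^n(0))\to H(f_0)$. Thus $f$ is an entropy solution with $\sup_t\|f(t)\|_{m,p}\leq\varepsilon$.

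Call the two limits $f^-$ and $f^+$. They have the same datum $f_0$, while $\rho[f^-]\leq\beta$ and $\rho[f^+]\geq2\beta$ almost everywhere on $O$. They are therefore distinct.
\end{proof}

\appendix

\section{Tools from kinetic theory}
The first lemma combines the local existence theorem, the smoothing theorem and the continuation criterion of Henderson--Snelson--Tarfulea \cite{HST1}, specialized to our data.

\begin{lemm}\label{HST}
Let $\gamma\in(-2,0)$ and $0\leq g\in C_c^\infty(\R^6)$. Then \eqref{e:L} has a nonnegative classical solution $f$ with datum $g$ on a maximal interval $[0,T_*)$. It is smooth for $t>0$ and $C^2$ in $(x,v)$ up to $t=0$. On compact subintervals of $[0,T_*)$, it decays in $v$ faster than any power, uniformly in $x$. If $T_*<\infty$, then
\[
\sup_{t<T_*,\ x\in\R^3}\int(1+|v|^2)f(t,x,v)\,dv=\infty.
\]
\end{lemm}

The second is the averaging lemma of DiPerna--Lions \cite{DL}.

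\begin{lemm}\label{average}
Suppose that $(\partial_t+v\cdot\nabla_x)f^n=\sum_{|\nu|\leq2}\partial_v^\nu g^n_\nu$, with $f^n$ and $g_\nu^n$ bounded in $L^2_{\rm loc}((0,1)\times\R^6)$. Then, for each $\psi\in C_c^\infty(\R^3)$, the sequence $\int f^n\psi\,dv$ is relatively compact in $L^2_{\rm loc}((0,1)\times\R^3)$.
\end{lemm}

\section{A barrier for thin gaps}
The following is a periodic version of the Gaussian barriers commonly used for parabolic equations in non-divergence form.

\begin{lemm}\label{Wlemma}
For each $\mu_*>0$, there are $\eta\in(0,\frac1{10})$ and a smooth positive function $W(\mu,z)$ on $[0,\mu_*]\times\R$, $1$-periodic in $z$, such that
\[
\partial_\mu W\geq\frac\lambda2\,\partial_z^2W\ \ \text{for all }\lambda\in[\tfrac12,1],\qquad W(0,z)\geq1\ \ \text{if }\dist(z,\Z)\leq4\eta,\qquad W(\mu_*,\cdot)\leq\frac14.
\]
\end{lemm}

\begin{proof}
Let $T=\mu+16\eta^2$ and $g(\mu,z)=T^{-1/4}e^{-z^2/(2T)}$. For $\lambda\in[\frac12,1]$,
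\[
\frac\lambda2\,\frac{\partial_z^2g}{g}=\frac\lambda2\Big(\frac{z^2}{T^2}-\frac1T\Big)\leq\frac{z^2}{2T^2}-\frac1{4T}=\frac{\partial_\mu g}{g}.
\]
Set $W(\mu,z)=4\sqrt\eta\sum_{l\in\Z}g(\mu,z-l)$. It satisfies the same differential inequality. If $\dist(z,\Z)\leq4\eta$, then $W(0,z)\geq2e^{-1/2}\geq1$. Finally, $W(\mu_*,\cdot)\leq C(\mu_*)\sqrt\eta$, which is at most $\frac14$ for small $\eta$.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{\refname}
\end{document}
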